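\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,mathrsfs,enumitem,hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Cl}{\mathscr{C}_\infty}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\abar}{\bar{\mathbf{a}}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\indc}{\mathbf{1}}
\newcommand{\step}[1]{\medskip\noindent{\it #1}\\}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{Fluctuations of harmonic functions on the supercritical percolation cluster}
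\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the scaling limit of the corrector on the supercritical percolation cluster in all dimensions $d\geq2$, settling a conjecture of Berger and Biskup. The limit is Gaussian, as they predicted, but it is never the Gaussian free field. We also prove a nondegenerate central limit theorem for the effective conductance of a cube. The strict inequalities behind these statements come from a rigidity property of the cluster: the edges of its harmonic embedding obey no common quadratic relation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
The infinite cluster of supercritical bond percolation on $\Z^d$ has a harmonic embedding, in which every vertex sits at the barycenter of its neighbors. The displacement of the vertices is called the corrector. It enters the proofs that random walk on the cluster converges to Brownian motion \cite{SS04,BB07,MP07}, where one only needs to know that it is small. Precise upper bounds on its size were found later \cite{AD18,Dar21}, but they say nothing about its law. Berger and Biskup \cite[Conjecture 5]{BB07} conjectured that the rescaled corrector converges to a vector of independent Gaussian free fields.

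In this article we find the limit, for every $d\geq 2$ and every supercritical parameter below one. It is Gaussian and has the predicted scaling, but it never has the predicted covariance. Our starting point is an idea of Bou-Rabee, Cooperman, and Dario \cite{BCD}: an exact constraint on harmonic functions cannot survive the opening and closing of edges. They used this to rule out Lipschitz harmonic functions and integer-valued ones of linear growth. We show that the conjectured covariance would impose a constraint of the same kind.

\subsection{Main results}
Fix $d\geq2$ and $\pp\in(\pp_c(d),1)$. Each edge $b$ of $\Z^d$ is independently open, $\ba(b)=1$, with probability $\pp$, and is otherwise closed, $\ba(b)=0$. We denote the infinite open cluster by $\Cl$ and write
\[
\Delta_{\Cl}u(x):=\sum_{y\sim x}(u(y)-u(x)),
\]
where the sum runs over the open edges at $x$. Almost surely there is a function $\ell:\Cl\to\R^d$, unique up to an additive constant, such that
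\[
\Delta_{\Cl}\ell=0\qquad\text{and}\qquad \chi(x):=\ell(x)-x=o(|x|).
\]
The function $\ell$ is the {\it harmonic embedding} and $\chi$ is the {\it corrector}.

For $x\in\Z^d$, let $[x]$ be the vertex of $\Cl$ closest to $x$, with ties broken lexicographically. The rescaled corrector is
\[
\chi_N(y):=N^{\frac d2-1}\chi\big([\lfloor Ny\rfloor]\big),\qquad y\in\R^d.
\]
A {\it test function} is a bounded measurable function $\varphi:\R^d\to\R$ with compact support. It is {\it balanced} if $\int\varphi=0$, in which case $\int\chi_N\varphi$ does not depend on the additive constant in $\chi$.

\begin{theorem}\label{thm:limit}
There are constants $\abar>0$ and $\alpha,\beta,\gamma$, depending only on $d$ and $\pp$, such that $\int\chi_N\varphi$ converges in law to $\Psi(\varphi)$, jointly for any finite family of balanced test functions. Here $\Psi$ is the centered $\R^d$-valued Gaussian field with covariance
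\[
\E[\Psi_i(\varphi)\Psi_j(\psi)]=\frac1{(2\pi)^d}\int_{\R^d}S_{ij}(k)\,\hat\varphi(k)\overline{\hat\psi(k)}\,dk,
\]
where
\begin{equation}\label{eq:S}
S_{ij}(k):=\frac{\delta_{ij}\big(\gamma|k|^2+(\alpha-\beta-2\gamma)k_i^2\big)+(\beta+\gamma)k_ik_j}{\abar^2|k|^4}.
\end{equation}
The same holds conditionally on any event of positive probability, such as $\{0\in\Cl\}$.
\end{theorem}

Equivalently, $-\abar\Delta\Psi=\nabla\cdot W$, where $W$ is a white noise with values in the symmetric matrices and with covariance tensor
\begin{equation}\label{eq:Q}
\cQ_{ij,mn}=\beta\,\delta_{ij}\delta_{mn}+\gamma(\delta_{im}\delta_{jn}+\delta_{in}\delta_{jm})+(\alpha-\beta-2\gamma)\indc_{\{i=j=m=n\}}.
\end{equation}
For uniformly elliptic coefficients, covariances of this form were discovered by Mourrat and Otto \cite{MO16}, and the corresponding limit theorems were proved in \cite{MN17,AKM17,DGO20}. These works do not cover percolation. To our knowledge, no scaling limit of the corrector on the cluster was known for any $\pp<1$.

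A scalar Gaussian field is a multiple of the Gaussian free field when its spectral density is a multiple of $|k|^{-2}$. Gu and Mourrat \cite{GM17} showed, by an expansion at small ellipticity contrast, that the limit of the corrector need not be of this type. Our second theorem is not perturbative: on the cluster, the free field does not occur for any parameter or in any direction.

\begin{theorem}\label{thm:never}
For every $d\geq2$ and $\pp\in(\pp_c(d),1)$,
\[
\alpha>\beta\geq\gamma>0.
\]
Consequently, there is no $p\in\R^d\setminus\{0\}$ for which $p\cdot\Psi$ is a multiple of the Gaussian free field, and no two coordinates of $\Psi$ are independent.
\end{theorem}

We can also describe the corrector without averaging. Dario \cite{Dar21} proved that $\chi(x)-\chi(0)$ is at most of order $\sqrt{\log|x|}$ when $d=2$, and of order one when $d\geq3$. The next theorem shows in particular that the two-dimensional bound is attained.

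\begin{theorem}\label{thm:pointwise}
The following hold as $|x|\to\infty$.
\begin{enumerate}[label=(\roman*)]
\item If $d=2$, then $(\chi([x])-\chi([0]))/\sqrt{\log|x|}$ converges in law to a centered Gaussian vector with covariance $\frac{\alpha+\gamma}{2\pi\abar^2}\,\mathrm{Id}$.
\item If $d\geq3$, choose the additive constant so that $x\mapsto\chi([x])$ is stationary and centered. Then
\[
\E\big[\chi_i([x])\chi_j([0])\big]=\Gamma_{ij}(x)+O\big(|x|^{2-d-\frac14}\big),
\]
where $\Gamma_{ij}$ is the homogeneous function of degree $2-d$ with Fourier transform $S_{ij}$. With this choice, Theorem~\ref{thm:limit} holds for all test functions.
\end{enumerate}
\end{theorem}

\subsection{Effective conductance}
Let $Q_N:=[-N,N]^d\cap\Z^d$, let $\partial Q_N$ be the set of its vertices with a coordinate equal to $\pm N$, and let $E(Q_N)$ be the set of edges with both ends in $Q_N$. The {\it effective conductance} of $Q_N$ is the symmetric matrix $A_N$ defined by
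\[
p\cdot A_Np:=\min\Big\{\sum_{b\in E(Q_N)}\ba(b)(\nabla u(b))^2\ :\ u(x)=p\cdot x\text{ on }\partial Q_N\Big\},\qquad p\in\R^d.
\]
Lower bounds on the variance of effective conductances go back to Wehr \cite{Weh97}. For the boundary condition above, Biskup, Salvi, and Wolff \cite{BSW14} proved a central limit theorem at small ellipticity contrast. For periodic versions, uniformly elliptic coefficients were treated in \cite{Nol14,Ros16,GN16}. We prove the central limit theorem for percolation, with the same constants as in Theorem~\ref{thm:limit}.

\begin{theorem}\label{thm:conductance}
As $N\to\infty$, the matrix $|Q_N|^{-1/2}(A_N-\E A_N)$ converges in law, and with its second moments, to a centered Gaussian symmetric matrix with covariance \eqref{eq:Q}. This covariance is positive definite on the space of symmetric matrices.
\end{theorem}

\subsection{Open questions}
Our proof of Theorem~\ref{thm:conductance} uses the maximum principle at the boundary of the cube, and does not apply to free boundary conditions.

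\begin{problem}
Prove a central limit theorem for the conductance between two opposite faces of $Q_N$, with the remaining faces insulated.
\end{problem}

The strict inequalities in Theorem~\ref{thm:never} are obtained by cutting a hole in the cluster. This cannot be done when all conductances are positive.

\begin{problem}
Show that, for any nonconstant i.i.d.\ uniformly elliptic conductances on $\Z^d$, $d\geq2$, the limit of the corrector is not a Gaussian free field.
\end{problem}

The tensor \eqref{eq:Q} is invariant under all rotations exactly when $\alpha=\beta+2\gamma$.

\begin{problem}
Does $(\beta+2\gamma)/\alpha$ tend to one as $\pp\downarrow\pp_c(d)$?
\end{problem}

\subsection{Method and paper outline}
All four theorems come from measuring the effect of one edge. Opening an edge $b$ adds a dipole to the harmonic embedding, by a formula from \cite[Lemma 3.3]{BCD}. We show that, to leading order, the resulting change in each of our observables is a deterministic linear function of a single random matrix $T_b$. This matrix is stationary, nonnegative, and of rank at most one. Summing the changes along a martingale gives the Gaussian limits. The use of a lexicographic martingale for this purpose follows \cite{BSW14}, and the use of Walsh expansions follows \cite{Ros16}. That one noise should drive all observables is the point of view of \cite{DGO20}.

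The nonnegativity of $T_b$ gives $\beta\geq\gamma$. If $\alpha=\beta$ or $\gamma=0$, then every closed edge with both ends in the cluster is mapped by $\ell$ into one fixed quadratic cone. We exclude this with a version of the surgery in \cite[Lemma 4.8]{BCD}. We empty a cube and place in it a wire with one broken edge, which reads off the difference of $\ell$ between any two points on the boundary of the cube.

Section~\ref{sec:prelim} recalls the results we use from percolation and homogenization. Section~\ref{sec:edge} introduces $T_b$ and the noise. We prove the convergence in Theorem~\ref{thm:conductance} in Section~\ref{sec:conductance}, its nondegeneracy and Theorem~\ref{thm:never} in Section~\ref{sec:rigidity}, and Theorems~\ref{thm:limit} and~\ref{thm:pointwise} in Section~\ref{sec:corrector}.

\section{Preliminaries}\label{sec:prelim}
The external inputs to the paper are Proposition~\ref{prop:connect} and Theorems~\ref{thm:corrector} and~\ref{thm:green}. The rest of this section is elementary.

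\subsection{Notation}
\begin{itemize}
\item Constants $C$ depend only on $d$, $\pp$, and any parameters fixed in the surrounding statement. They may vary between lines.
\item We write $|\cdot|$ for the Euclidean norm of a vector or matrix, $\langle x\rangle:=1+|x|$, and $B_r(x)$ for the closed ball of radius $r$ about $x$. The oscillation of a function on a set is the diameter of its range there.
\item An edge $b$ has endpoints $b_-$ and $b_+=b_-+e_i$ for some $i$, and $\nabla u(b):=u(b_+)-u(b_-)$. We use this for closed edges too, whenever $u$ is defined at both endpoints.
\item The norm of $L^q(\P)$ is $\|\cdot\|_q$. A family of random variables has {\it bounded moments} if it is bounded in $L^q(\P)$ for every $q<\infty$.
\item If $F$ is an object that depends on the configuration, $F^{b,1}$ and $F^{b,0}$ are its values when $b$ is forced to be open and closed, respectively. We set $\partial_bF:=F^{b,1}-F^{b,0}$.
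\item The error kernel used throughout is
\[
\kappa(x):=\langle x\rangle^{\frac34-d}.
\]
It belongs to $\ell^2(\Z^d)$ for every $d\geq2$.
\end{itemize}

\subsection{Finite energy}
Since $0<\pp<1$, we have
\begin{equation}\label{eq:fe}
\|F^{b,0}\|_q+\|F^{b,1}\|_q\leq C\|F\|_q\qquad\text{for all }q\geq1.
\end{equation}
Likewise, changing a given finite set of edges preserves null sets, and there are countably many such changes. So a property that holds almost surely holds, almost surely, for all finite modifications of the configuration at once. We apply this to the uniqueness of the infinite cluster and to every almost sure statement below.

\subsection{Connectivity of the cluster}
The following bounds are standard; see \cite[Chapter 8]{Gri99} and \cite{PP96,AP96}.

\begin{prop}\label{prop:connect}
There are random variables $(R(x))_{x\in\Z^d}$ with bounded moments such that:
\begin{enumerate}[label=(\roman*)]
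\item $|x-[x]|\leq R(x)$;
\item if the open cluster of $x$ is finite, its diameter is at most $R(x)$;
\item if $x,y\in\Cl$ and $|x-y|=1$, then $x$ and $y$ are joined by an open path of length at most $R(x)$.
\end{enumerate}
\end{prop}

\subsection{Homogenization of the corrector and the Green's function}
The Liouville property below is from \cite{BDKY15}. The estimate is from \cite{AD18,Dar21}, in the form recorded in \cite[Theorem 2.5]{BCD}.

\begin{theorem}\label{thm:corrector}
Almost surely, every harmonic function on $\Cl$ which is $o(|x|)$ is constant. For each $\delta>0$ there are random variables $(M_\delta(x))_{x\in\Z^d}$ with bounded moments such that
\begin{equation}\label{eq:osc}
\osc_{\Cl\cap B_r(x)}\chi\leq C(r+M_\delta(x))^\delta\qquad\text{for all }r>0.
\end{equation}
\end{theorem}

In particular, the variables $|\nabla\ell(b)|\indc_{\{b_-,b_+\in\Cl\}}$ have bounded moments.

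Let $\abar>0$ be the homogenized conductivity of the cluster, and let $\bar G$ be the fundamental solution of $-\abar\Delta$ on $\R^d$. We set
\[
K(x):=\nabla\bar G(x)\quad\text{for }x\neq0,\qquad K(0):=0.
\]
Thus $K$ is homogeneous of degree $1-d$, and $K(x)=-x/(2\pi\abar|x|^2)$ when $d=2$. Part (i) of the next theorem follows from \cite[Theorem 2]{DG21}. Part (ii) is \cite[Proposition 2.6]{BCD} with $\delta=1/4$, read on one open edge.

\begin{theorem}\label{thm:green}
Almost surely, for each $y\in\Cl$ there is a function $G(\cdot,y)$ on $\Cl$ with $-\Delta_{\Cl}G(\cdot,y)=\delta_y$ and the following properties.
\begin{enumerate}[label=(\roman*)]
\item As $|x|\to\infty$, we have $G(x,y)\to0$ if $d\geq3$, and $G(x,y)\sim-(2\pi\abar)^{-1}\log|x|$ if $d=2$.
\item There are random variables $(M(y))_{y\in\Z^d}$ with bounded moments such that, for every open edge $b$ of $\Cl$ with $|b_--y|\geq M(y)$,
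\[
\big|\nabla G(b,y)-\nabla\ell(b)\cdot K(b_--y)\big|\leq C\kappa(b_--y).
\]
Here $\nabla G(b,y):=G(b_+,y)-G(b_-,y)$.
\end{enumerate}
\end{theorem}

For a finitely supported $f$ on $\Cl$, write $Gf:=\sum_yG(\cdot,y)f(y)$. We need two more properties of $G$.

\begin{lemma}\label{lem:green}
The following hold almost surely.
\begin{enumerate}[label=(\roman*)]
\item $|\nabla G(b,y)|\leq1$ for every open edge $b$ of $\Cl$ and every $y\in\Cl$.
\item If $f$ and $g$ are finitely supported on $\Cl$ and each sums to zero, then
\[
\sum_xf(x)\,Gg(x)=\sum_b\nabla Gf(b)\,\nabla Gg(b)=\sum_xg(x)\,Gf(x),
\]
where $b$ runs over the open edges of $\Cl$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (i), suppose that $\nabla G(b,y)\neq0$, and let $t$ be the larger of the values of $G(\cdot,y)$ at the ends of $b$. If $d\geq3$, then $G\geq0$ by the maximum principle, so $t>0$. In all dimensions, the set $U:=\{G(\cdot,y)\geq t\}$ is therefore finite. Sum the equation for $G$ over $U$. The decrements of $G(\cdot,y)$ along the open edges leaving $U$ are positive and add up to at most one, and $b$ is one of these edges.

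For (ii), set $u:=Gf$ and $v:=Gg$. Since $f$ sums to zero, $\sum_yf(y)K(x-y)=O(|x|^{-d})$. By \eqref{eq:osc}, $\nabla\ell(b)=O(|b_-|^{1/4})$. Theorem~\ref{thm:green} then shows that $\nabla u$ and $\nabla v$ are $O(\kappa(b_-))$ and that $v(x)=O(\log|x|)$. Let $\eta$ be a cutoff which equals one on $B_r(0)$, vanishes outside $B_{2r}(0)$, and has $|\nabla\eta|\leq C/r$. For large $r$,
\[
\sum_xf(x)v(x)=\sum_b\eta(b_+)\nabla u(b)\nabla v(b)+\sum_bv(b_-)\nabla u(b)\nabla\eta(b).
\]
The last sum is $O(r^{-1/4}\log r)$. The first converges to $\sum_b\nabla u(b)\nabla v(b)$ because $\kappa\in\ell^2$. This proves one equality, and the other follows by symmetry.
\end{proof}

\subsection{An orthogonal decomposition}
For a finite set $J$ of edges, let
\[
\sigma_J:=\prod_{b\in J}\frac{\ba(b)-\pp}{\sqrt{\pp(1-\pp)}}.
\]
These functions form an orthonormal basis of $L^2(\P)$, the Walsh basis. If $F\in L^2(\P)$, then $F-(\ba(b)-\pp)\partial_bF$ does not depend on $\ba(b)$. Hence
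\begin{equation}\label{eq:walsh}
\E[F\sigma_{J\cup\{b\}}]=\sqrt{\pp(1-\pp)}\;\E[\partial_bF\,\sigma_J]\qquad\text{for }b\notin J.
\end{equation}

Order the edges lexicographically by $b_-$, and then by direction. This order is invariant under translations. Let $\cF_b$ be the $\sigma$-algebra generated by the edges that strictly precede $b$. Let $P_b$ be the orthogonal projection onto the closed span of those $\sigma_J$ for which $b$ is the last edge of $J$. Every nonempty finite set has a last edge, so \eqref{eq:walsh} gives the orthogonal decomposition
\begin{equation}\label{eq:decomp}
F-\E F=\sum_bP_bF,\qquad P_bF=(\ba(b)-\pp)\,\E[\partial_bF\mid\cF_b].
\end{equation}
We apply this entrywise to vectors and matrices.

\section{Changing one edge}\label{sec:edge}
In this section we compute how the harmonic embedding responds when an edge is opened. We then build from this response the noise that drives all of our limit theorems.

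Call an edge $b$ {\it active} if both of its endpoints belong to $\Cl^{b,0}$. Part (ii) of the next lemma is the one-edge case of \cite[Lemma 3.3]{BCD}, supplemented with the sign information that we need.

\begin{lemma}\label{lem:flip}
Almost surely, the following hold for every edge $b$, up to additive constants.
\begin{enumerate}[label=(\roman*)]
\item If $b$ is not active, then $\ell^{b,1}=\ell^{b,0}$ on $\Cl^{b,0}$. The set $\Cl^{b,1}\setminus\Cl^{b,0}$ is either empty, or is the finite cluster of an endpoint of $b$ when $b$ is closed.
\item If $b$ is active, then $\Cl^{b,0}$ and $\Cl^{b,1}$ have the same vertices, and
\begin{equation}\label{eq:dipole}
\ell^{b,1}-\ell^{b,0}=-\nabla\ell^{b,0}(b)\,v,\qquad v:=G^{b,1}(\delta_{b_+}-\delta_{b_-}).
\end{equation}
Moreover, $\nabla\ell^{b,1}(b)=(1-\rho_b)\nabla\ell^{b,0}(b)$ for some $\rho_b\in(0,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
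If neither endpoint is in $\Cl^{b,0}$, opening $b$ does not affect the infinite cluster. If exactly one is, opening $b$ attaches a finite cluster at that endpoint. Extending $\ell^{b,0}$ to the finite cluster by its value at that endpoint gives a harmonic function. Uniqueness of the embedding now proves (i).

Suppose that $b$ is active. In the configuration with $b$ open, the Laplacian of $\ell^{b,0}$ is $(\delta_{b_-}-\delta_{b_+})\nabla\ell^{b,0}(b)$. The two sides of \eqref{eq:dipole} therefore have the same Laplacian. Both are $o(|x|)$, so they differ by a constant. Taking the gradient across $b$ gives the last formula with $\rho_b:=\nabla v(b)$.

By Lemma~\ref{lem:green}(ii), $\rho_b$ is the total energy of $v$. It is positive since $v$ is not constant. As $b$ is active, another open path joins its endpoints, and $v$ is not constant on that path. Hence $\rho_b>\rho_b^2$, and so $\rho_b<1$.
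\end{proof}

Define
\begin{equation}\label{eq:T}
T_b:=\nabla\ell^{b,0}(b)\otimes\nabla\ell^{b,1}(b)=(1-\rho_b)\,\nabla\ell^{b,0}(b)\otimes\nabla\ell^{b,0}(b)
\end{equation}
if $b$ is active, and $T_b:=0$ otherwise. The matrices $T_b$ are symmetric, nonnegative, and stationary, and $T_b$ does not depend on $\ba(b)$. They have bounded moments by \eqref{eq:fe} and \eqref{eq:osc}. The {\it noise} and its covariance are
\begin{equation}\label{eq:noise}
\xi_b:=(\ba(b)-\pp)\,\E[T_b\mid\cF_b],\qquad\xi(x):=\sum_{b:\,b_-=x}\xi_b,\qquad\cQ_{ij,mn}:=\E[\xi_{ij}(0)\xi_{mn}(0)].
\end{equation}
The entries of $\xi_b$ lie in the range of $P_b$. Thus $\xi$ is a stationary, centered field whose values at distinct sites are uncorrelated. We check in Section~\ref{sec:conductance} that $\cQ$ has the form \eqref{eq:Q}.

\begin{lemma}\label{lem:clt}
Let $c_N:\Z^d\to\R^{d\times d}$ be deterministic, with
\[
\sup_N\sum_x|c_N(x)|^2<\infty\qquad\text{and}\qquad\sup_x|c_N(x)|\to0.
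\]
Set $Z_N:=\sum_x\tr(c_N(x)\xi(x))$, and suppose that $\E Z_N^2\to s^2$. Then $Z_N$ converges in law to a centered Gaussian of variance $s^2$. The same holds conditionally on any event of positive probability.
\end{lemma}

\begin{proof}
After a change in $Z_N$ which tends to zero in $L^2$, we may assume that each $c_N$ has finite support. Let $\xi^r(x)$ be the conditional expectation of $\xi(x)$ given the edges with $b_-\in B_r(x)$, and define $Z_N^r$ with $\xi^r$ in place of $\xi$. This conditioning only deletes terms from the Walsh expansion, so the differences $\xi(x)-\xi^r(x)$ are still uncorrelated. Hence
\begin{equation}\label{eq:trunc}
\sup_N\|Z_N-Z_N^r\|_2\leq C\|\xi(0)-\xi^r(0)\|_2\longrightarrow0\qquad\text{as }r\to\infty.
\end{equation}

The field $\xi^r$ is bounded and centered, and has range of dependence $2r$. A joint cumulant of its values vanishes unless the sites involved are linked by steps of length at most $2r$. For $m\geq3$, the $m$-th cumulant of $Z_N^r$ is therefore at most $C(r,m)\sum_x|c_N(x)|^m$ in absolute value, which tends to zero. So every subsequential limit of $Z_N^r$ is a centered Gaussian, with variance the limit of $\E(Z_N^r)^2$. The first claim follows from \eqref{eq:trunc}.

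If an event depends on finitely many edges, then it is independent of $Z_N^r$ once a fixed finite number of terms is removed, and these terms tend to zero. Any event can be approximated in probability by such events. This proves the second claim.
\end{proof}

\section{The effective conductance}\label{sec:conductance}
In this section we prove the convergence in Theorem~\ref{thm:conductance}. The derivative of $A_N$ with respect to an edge is a finite-volume version of $T_b$. We compare the two using the maximum principle and the sublinearity of the corrector.

\begin{prop}\label{prop:conductance}
For every $N\geq1$,
\[
\sum_{b\in E(Q_N)}\E\big|\partial_bA_N-T_b\big|^2\leq CN^{d-\frac12}.
\]
\end{prop}

\begin{proof}[Proof of the convergence in Theorem~\ref{thm:conductance} assuming Proposition~\ref{prop:conductance}]
We have $\partial_bA_N=0$ for $b\notin E(Q_N)$, and only $O(N^{d-1})$ such edges have $b_-\in Q_N$. By \eqref{eq:decomp} and \eqref{eq:noise},
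\begin{equation}\label{eq:AN}
\Big\|A_N-\E A_N-\sum_{x\in Q_N}\xi(x)\Big\|_2\leq CN^{\frac d2-\frac14}.
\end{equation}
So the covariance of $|Q_N|^{-1/2}A_N$ converges to the tensor $\cQ$ of \eqref{eq:noise}. Convergence in law follows from Lemma~\ref{lem:clt} and the Cram\'er--Wold device.

For any signed permutation matrix $O$, the matrices $A_N$ and $OA_NO^T$ have the same law. Hence $\cQ$ is invariant under sign changes and permutations of the coordinates. By the sign changes, $\cQ_{ij,mn}$ vanishes unless its four indices can be matched in equal pairs. By the permutations and the symmetry of $\xi(0)$, the tensor has the form \eqref{eq:Q} with
\begin{equation}\label{eq:abc}
\alpha:=\E[\xi_{11}(0)^2],\qquad\beta:=\E[\xi_{11}(0)\xi_{22}(0)],\qquad\gamma:=\E[\xi_{12}(0)^2].\qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:conductance}]
We may assume that $N$ is large. Let $u:Q_N\to\R^d$ be the function whose $i$-th coordinate is the minimizer for $p=e_i$. It is determined on the open components of $Q_N$ that meet $\partial Q_N$. On any other component, we set it equal to the lexicographically first vertex of that component. Then $u(x)=x$ on $\partial Q_N$, the function $u$ is harmonic for the open edges at all other vertices, and
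\[
A_N=\sum_{b\in E(Q_N)}\ba(b)\,\nabla u(b)\otimes\nabla u(b).
\]
By the maximum principle, $u(x)$ lies in the convex hull of the component of $x$.

\step{Step 1: The derivative of $A_N$.}
The difference $u^{b,1}-u^{b,0}$ vanishes on $\partial Q_N$. Summation by parts therefore gives, for $j\in\{0,1\}$,
\[
A_N^{b,j}=\sum_{b'\in E(Q_N)}\ba^{b,j}(b')\,\nabla u^{b,0}(b')\otimes\nabla u^{b,1}(b').
\]
Subtracting these two identities, we obtain
\begin{equation}\label{eq:dA}
\partial_bA_N=\nabla u^{b,0}(b)\otimes\nabla u^{b,1}(b).
\end{equation}
In particular, $|\partial_bA_N|\leq CN^2$.

\step{Step 2: Comparison with the harmonic embedding.}
Set $n:=N^{1/(2d+10)}$. Let $\cG$ be the event that $R(x)\leq n$ for all $x\in Q_N$, and that the oscillation of $\chi$ on $\Cl\cap Q_N$ is at most $n$. By Proposition~\ref{prop:connect} and \eqref{eq:osc}, $\P[\cG^c]$ decays faster than any power of $N$. In this step we restrict to $\cG$, and normalize $\chi$ so that $|\chi|\leq n$ on $\Cl\cap Q_N$.

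Let $w:=u-\ell$ on $\Cl\cap Q_N$. This function equals $-\chi$ on $\partial Q_N$ and is harmonic elsewhere. Every open component of $\Cl\cap Q_N$ meets $\partial Q_N$, so $|w|\leq n$. Thus $|u(x)-x|\leq2n$ on $\Cl\cap Q_N$. The same bound holds on finite clusters, since their diameters are at most $n$. Hence, for all $b\in E(Q_N)$,
\begin{equation}\label{eq:sup}
|\nabla u(b)|+|\nabla\ell(b)|\indc_{\{b_-,b_+\in\Cl\}}\leq Cn.
\end{equation}
The function $w$ minimizes the energy among functions with its boundary values. Comparing it with $-\chi\indc_{\partial Q_N}$ gives
\begin{equation}\label{eq:energy}
\sum_{b\in E(Q_N)}\ba(b)\indc_{\{b_-\in\Cl\}}|\nabla w(b)|^2\leq CN^{d-1}n^2.
\end{equation}

Call $b\in E(Q_N)$ {\it deep} if $b_-$ is at distance more than $n+1$ from $\partial Q_N$. For a deep edge, open or closed, set
\[
Y_b:=|\nabla w(b)|\,\indc_{\{b_-,b_+\in\Cl\}}\,\indc_{\cG}.
\]
If $Y_b\neq0$, the endpoints of $b$ are joined by an open path in $Q_N$ of length at most $n$. Each edge lies on at most $Cn^d$ of these paths. The Cauchy--Schwarz inequality and \eqref{eq:energy} give
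\begin{equation}\label{eq:Y}
\sum_{b\text{ deep}}Y_b^2\leq CN^{d-1}n^{d+3}.
\end{equation}

\step{Step 3: Conclusion.}
Let $\cG_b$ be the event that $\cG$ holds both with $b$ open and with $b$ closed. By \eqref{eq:fe}, its complement has probability smaller than any power of $N$. Since $|\partial_bA_N|\leq CN^2$ and $T_b$ has bounded moments, the complements contribute at most $C$ to the sum in the proposition. On $\cG_b$ there are three cases.

If $b$ is not deep, then $|\partial_bA_N-T_b|\leq Cn^2$ by \eqref{eq:dA} and \eqref{eq:sup}. There are at most $CN^{d-1}n$ such edges.

Suppose that $b$ is deep and not active. When $b$ is closed, one of its endpoints lies in a finite cluster contained in $Q_N\setminus\partial Q_N$. If the other endpoint lies in the same cluster, then $u^{b,1}$ is constant on that cluster. Otherwise, we sum the equation for $u^{b,1}$ over the cluster. Either way $\nabla u^{b,1}(b)=0$, and so $\partial_bA_N=0=T_b$.

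If $b$ is deep and active, then \eqref{eq:T}, \eqref{eq:dA}, and \eqref{eq:sup} give
\[
|\partial_bA_N-T_b|\leq Cn\big(Y_b^{b,0}+Y_b^{b,1}\big).
\]
Combining the three cases with \eqref{eq:fe} and \eqref{eq:Y}, the sum in the proposition is at most $CN^{d-1}n^{d+5}=CN^{d-1/2}$.
\end{proof}

\section{Quadratic relations in the harmonic embedding}\label{sec:rigidity}
In this section we prove Theorem~\ref{thm:never} and finish the proof of Theorem~\ref{thm:conductance}. We first show that a degeneracy of $\cQ$ forces an exact identity at every active edge. We then contradict that identity by modifying the configuration in a cube.

\begin{lemma}\label{lem:degenerate}
Let $H$ be a deterministic symmetric matrix. If $\tr(H\xi(0))=0$ almost surely, then $\tr(HT_b)=0$ almost surely for every edge $b$.
\end{lemma}

\begin{proof}
Let $F_N:=\tr(HA_N)$. By \eqref{eq:AN} and the hypothesis, $\Var F_N\leq CN^{d-1/2}$. Fix an edge $b$ and a finite set of edges $J$ not containing $b$, and set $m:=\E[\tr(HT_b)\sigma_J]$. By \eqref{eq:walsh} and stationarity, whenever $b+x\in E(Q_N)$,
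\[
\E\big[F_N\,\sigma_{(J\cup\{b\})+x}\big]=\sqrt{\pp(1-\pp)}\,(m+r_x),\qquad|r_x|\leq|H|\,\|\partial_{b+x}A_N-T_{b+x}\|_2.
\]
The sets $(J\cup\{b\})+x$ are nonempty and distinct, so Bessel's inequality gives
\[
\sum_x(m+r_x)^2\leq C\Var F_N\leq CN^{d-\frac12}.
\]
Proposition~\ref{prop:conductance} gives the same bound for $\sum_xr_x^2$. There are at least $N^d$ values of $x$, so letting $N\to\infty$ shows that $m=0$. Since $T_b$ does not depend on $\ba(b)$, all Walsh coefficients of $\tr(HT_b)$ vanish.
\end{proof}

The main point of the section is the following rigidity statement.

\begin{prop}\label{prop:rigidity}
Let $H$ be a deterministic symmetric matrix. Suppose that, almost surely,
\begin{equation}\label{eq:cone}
\nabla\ell(b)\cdot H\nabla\ell(b)=0\quad\text{for every closed edge $b$ with both endpoints in }\Cl.
\end{equation}
Then $H=0$.
\end{prop}

\begin{proof}[Proof of Theorems~\ref{thm:never} and~\ref{thm:conductance} assuming Proposition~\ref{prop:rigidity}]
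Suppose that $H$ is symmetric and $\tr(H\xi(0))=0$ almost surely. A closed edge with both endpoints in $\Cl$ is active. By Lemma~\ref{lem:degenerate}, formula \eqref{eq:T}, and the bound $\rho_b<1$, the relation \eqref{eq:cone} holds. Hence $H=0$. This shows that $\cQ$ is positive definite on symmetric matrices, and completes the proof of Theorem~\ref{thm:conductance}. In particular, by \eqref{eq:abc},
\[
\gamma=\E[\xi_{12}(0)^2]>0\qquad\text{and}\qquad\alpha-\beta=\tfrac12\E\big[(\xi_{11}(0)-\xi_{22}(0))^2\big]>0.
\]

The matrix $D^b:=\E[T_b\mid\cF_b]$ is nonnegative and independent of $\ba(b)$. Since the $\xi_b$ are uncorrelated,
\[
\beta-\gamma=\pp(1-\pp)\sum_{b:\,b_-=0}\E\big[D^b_{11}D^b_{22}-(D^b_{12})^2\big]\geq0.
\]
This proves the chain of inequalities.

By \eqref{eq:S}, the field $p\cdot\Psi$ is a multiple of the Gaussian free field exactly when the quadratic form
\[
k\longmapsto\gamma|p|^2|k|^2+(\beta+\gamma)(p\cdot k)^2+(\alpha-\beta-2\gamma)\sum_ip_i^2k_i^2
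\]
is a multiple of $|k|^2$. If $p_ip_j\neq0$ for some $i\neq j$, the coefficient of $k_ik_j$ is $2(\beta+\gamma)p_ip_j$, which is not zero. Otherwise $p$ is a multiple of some $e_i$, and the form equals $|p|^2(\gamma|k|^2+(\alpha-\gamma)k_i^2)$, with $\alpha>\gamma$. In neither case is it a multiple of $|k|^2$. Finally, $S_{ij}$ is not identically zero for $i\neq j$, so $\Psi_i$ and $\Psi_j$ are correlated.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:rigidity}]
By finite energy, we may fix a configuration such that it and all of its finite modifications have the following properties: the infinite cluster is unique, Proposition~\ref{prop:connect}(i) holds with $R(x)=o(|x|)$, the harmonic embedding exists, sublinear harmonic functions are constant, and \eqref{eq:cone} holds. The condition on $R$ follows from its moment bounds and the Borel--Cantelli lemma.

\step{Step 1: Cutting a hole.}
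For $p\neq0$ the function $p\cdot\ell$ is not constant, as one sees by evaluating it at $[\lfloor tp\rfloor]$ for large $t$. So $\ell(\Cl)$ is not contained in an affine hyperplane. Choose a cube $Q=Q_n$ such that $\ell(\Cl\cap Q)$ is not contained in one either.

Close every edge which has an endpoint in $Q$. Let $\Cl'$ and $\ell'$ be the infinite cluster and the harmonic embedding of the new configuration. We have removed finitely many edges and the infinite cluster is still unique, so $\Cl\setminus\Cl'$ is finite. Let $Z$ be the set of vertices of $\Cl'$ which have a lattice neighbor in $Q$. It is nonempty, because $\Cl$ is connected and meets $Q$.

\step{Step 2: The set $\ell'(Z)$ is not contained in an affine hyperplane.}
Suppose that $p\cdot\ell'$ takes a single value $m$ on $Z$, for some $p\neq0$. Define $h$ on $\Cl$ by $h:=p\cdot\ell'$ on $\Cl'$ and $h:=m$ on $\Cl\setminus\Cl'$.

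Consider an open edge of $\Cl$ which is not an open edge of $\Cl'$. Each of its endpoints lies in $Z$ or outside $\Cl'$, so $h$ equals $m$ at both. It follows that $h$ is harmonic on $\Cl$. Since $h(x)-p\cdot x=o(|x|)$, the function $h-p\cdot\ell$ is constant. Then $p\cdot\ell$ is constant on $\Cl\cap Q$, contrary to the choice of $Q$.

\step{Step 3: Inserting a broken wire.}
Let $x,y\in Z$ be distinct. Choose a self-avoiding lattice path $x,v_1,\ldots,v_k,y$ with $k\geq1$ and all $v_i\in Q$. Starting from the configuration of Step 1, open all edges of this path except the first one, $b=\{x,v_1\}$.

The vertices of $Q$ were isolated, so the new infinite cluster is $\Cl'$ with a path dangling from $y$. Its harmonic embedding equals $\ell'$ on $\Cl'$ and equals $\ell'(y)$ on the dangling path. The edge $b$ is closed and both of its endpoints are in the new cluster. Applying \eqref{eq:cone} to $b$, we obtain
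\begin{equation}\label{eq:pairs}
(\ell'(x)-\ell'(y))\cdot H(\ell'(x)-\ell'(y))=0\qquad\text{for all }x,y\in Z.
\end{equation}

\step{Step 4: Conclusion.}
Fix $x_0\in Z$ and set $U_x:=\ell'(x)-\ell'(x_0)$. Applying \eqref{eq:pairs} to the pairs $(x,x_0)$, $(y,x_0)$, and $(x,y)$ gives $U_x\cdot HU_y=0$ for all $x,y\in Z$. By Step 2, the vectors $U_x$ span $\R^d$. Hence $H=0$.
\end{proof}

\section{The scaling limit of the corrector}\label{sec:corrector}
In this section we prove Theorems~\ref{thm:limit} and~\ref{thm:pointwise}. For a finitely supported $f:\Z^d\to\R$ which sums to zero, define
\[
X(f):=\sum_xf(x)\chi([x]).
\]
The dipole formula \eqref{eq:dipole} expresses $\partial_bX(f)$ through the Green's function. We homogenize the Green's function and find $T_b$ once more. Both theorems then reduce to computations with the deterministic kernel $K$.

\begin{prop}\label{prop:corrector}
For every such $f$, the vector $X(f)$ is square integrable and centered, and for every edge $b$,
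\begin{equation}\label{eq:dX}
\big\|\partial_bX(f)+T_b\,(K*f)(b_-)\big\|_2\leq C\,(|f|*\kappa)(b_-).
\end{equation}
The constant $C$ does not depend on $f$.
\end{prop}

By \eqref{eq:decomp}, the proposition implies that
\begin{equation}\label{eq:PX}
\big\|P_bX(f)+\xi_b\,(K*f)(b_-)\big\|_2\leq C\,(|f|*\kappa)(b_-),
\end{equation}
and hence, by orthogonality, that
\begin{equation}\label{eq:rep}
\Big\|X(f)+\sum_x\xi(x)\,(K*f)(x)\Big\|_2\leq C\,\big\||f|*\kappa\big\|_{\ell^2}.
\end{equation}
The series converges in $L^2(\P)$ because $(K*f)(x)=O(|x|^{-d})$. We will also use that, for $c,c':\Z^d\to\R^d$ in $\ell^2$,
\begin{equation}\label{eq:cov}
\E\Big[\Big(\sum_x\xi(x)c(x)\Big)_i\Big(\sum_x\xi(x)c'(x)\Big)_j\Big]=\sum_{m,n}\cQ_{im,jn}\sum_xc_m(x)c'_n(x).
\end{equation}

\subsection{Reduction to the effect of one edge}

\begin{proof}[Proof of Theorem~\ref{thm:limit} assuming Proposition~\ref{prop:corrector}]
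Let $\varphi$ be a balanced test function, and set
\[
f_N(x):=\int_{x+[0,1)^d}\varphi(y/N)\,dy.
\]
Then $f_N$ sums to zero and $\int\chi_N\varphi=N^{-d/2-1}X(f_N)$. The function $f_N$ is bounded and is supported in a ball of radius $CN$. Therefore
\[
(|f_N|*\kappa)(x)\leq CN^{\frac34}\langle x/N\rangle^{\frac34-d}\qquad\text{and}\qquad\big\||f_N|*\kappa\big\|_{\ell^2}\leq CN^{\frac d2+\frac34}.
\]
By \eqref{eq:rep}, with $c_N^\varphi:=N^{-d/2-1}K*f_N$,
\begin{equation}\label{eq:approx}
\Big\|\int\chi_N\varphi+\sum_x\xi(x)c_N^\varphi(x)\Big\|_2\leq CN^{-\frac14}.
\end{equation}

By the homogeneity of $K$,
\[
N^{\frac d2}c_N^\varphi(\lfloor Ny\rfloor)=\int K\Big(\frac{\lfloor Ny\rfloor-\lfloor Ny'\rfloor}{N}\Big)\varphi(y')\,dy'.
\]
The kernel on the right is bounded by $C|y-y'|^{1-d}$. So the integral is bounded uniformly in $y$ and $N$, and converges to $(K*\varphi)(y)$ for each $y$. Since $\varphi$ is balanced, it is also bounded by $C\langle y\rangle^{-d}$, and so it converges in $L^2(\R^d)$. We conclude that $\sup|c_N^\varphi|\leq CN^{-d/2}$ and that, for any two balanced test functions,
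\[
\sum_xc^\varphi_{N,m}(x)\,c^\psi_{N,n}(x)\longrightarrow\int(K_m*\varphi)(K_n*\psi)=\frac1{(2\pi)^d}\int\frac{k_mk_n}{\abar^2|k|^4}\,\hat\varphi(k)\overline{\hat\psi(k)}\,dk.
\]
By \eqref{eq:Q}, the sum $\sum_{m,n}\cQ_{im,jn}k_mk_n$ is the numerator in \eqref{eq:S}. The theorem now follows from \eqref{eq:cov}, \eqref{eq:approx}, Lemma~\ref{lem:clt}, and the Cram\'er--Wold device.
\end{proof}

\begin{remark}
The proof gives $\|\int\chi_N\varphi\|_2\leq C\sup|\varphi|$ for balanced $\varphi$ supported in a fixed cube. Applying this to the nonconstant Fourier modes of the cube shows that $\chi_N$, minus its average on the cube, is tight in the periodic Sobolev space $H^{-s}$ for every $s>d/2$. So the convergence holds in these spaces as well.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:pointwise} assuming Proposition~\ref{prop:corrector}]
We treat the two parts separately.

\step{Step 1: Dimension two.}
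Take $f:=\delta_x-\delta_0$. The right side of \eqref{eq:rep} is at most $2C\|\kappa\|_{\ell^2}$, and $(K*f)(y)=K(y-x)-K(y)$ is bounded uniformly in $x$ and $y$. On the disc $|y|\leq|x|/2$ we have $K(y-x)=O(|x|^{-1})$, and therefore
\[
\sum_{|y|\leq|x|/2}(K_m*f)(y)(K_n*f)(y)=\sum_{|y|\leq|x|/2}K_m(y)K_n(y)+O(1)=\frac{\delta_{mn}\log|x|}{4\pi\abar^2}+O(1).
\]
The disc of the same radius about $x$ contributes the same amount. Outside the two discs, $|(K*f)(y)|\leq C|x||y|^{-2}$, which contributes $O(1)$. Since $\sum_m\cQ_{im,jm}=(\alpha+\gamma)\delta_{ij}$ when $d=2$, part (i) follows from \eqref{eq:cov} and Lemma~\ref{lem:clt}.

\step{Step 2: The stationary normalization for $d\geq3$.}
Let $\theta(x):=\langle x\rangle^{1-d}$. Then $\theta\in\ell^2$ and $|K|+\kappa\leq C\theta$, so \eqref{eq:rep} gives
\[
\|X(f)\|_2\leq C\big\||f|*\theta\big\|_{\ell^2}.
\]
Let $g_n$ be the uniform probability mass function on $Q_n$. By Plancherel's theorem, $g_n*\theta\to0$ in $\ell^2$. Hence $X(\delta_x-g_n)$ converges in $L^2(\P)$ to a centered vector $V(x)$, and the limit is unchanged if $g_n$ is translated by a fixed vector. So $V$ is stationary. Also $V(x)-V(y)=\chi([x])-\chi([y])$, so $V$ is the normalization in the theorem.

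Letting $n\to\infty$ in \eqref{eq:PX}, we get
\begin{equation}\label{eq:PV}
\big\|P_bV(x)+\xi_bK(b_--x)\big\|_2\leq C\kappa(b_--x).
\end{equation}
Thus \eqref{eq:rep} holds for every finitely supported $f$, whether or not it sums to zero. The proof of Theorem~\ref{thm:limit} then applies to all test functions, with the square integrable bound $C\langle y\rangle^{1-d}$ in place of $C\langle y\rangle^{-d}$.

\step{Step 3: The covariance for $d\geq3$.}
By \eqref{eq:decomp}, \eqref{eq:cov}, and \eqref{eq:PV},
\[
\Big|\E[V_i(x)V_j(0)]-\sum_{m,n}\cQ_{im,jn}\sum_yK_m(y-x)K_n(y)\Big|\leq C(\kappa*\theta)(x)\leq C|x|^{\frac74-d}.
\]
We may replace the sum over $y$ by an integral at a cost of $O(|x|^{1-d}\log|x|)$. Indeed, the unit cells near $0$ and $x$ contribute $O(|x|^{1-d})$. On any other cell, the integrand oscillates by at most
\[
C\big(\langle y\rangle^{-d}\langle y-x\rangle^{1-d}+\langle y\rangle^{1-d}\langle y-x\rangle^{-d}\big).
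\]
The resulting function $\sum_{m,n}\cQ_{im,jn}\int K_m(y-x)K_n(y)\,dy$ is homogeneous of degree $2-d$ and has Fourier transform $S_{ij}$, so it equals $\Gamma_{ij}(x)$.
\end{proof}

\subsection{The effect of one edge on the corrector}
We finish by proving the estimate on which this section rests.

\begin{proof}[Proof of Proposition~\ref{prop:corrector}]
We first check that $X(f)$ is centered, and then prove \eqref{eq:dX} separately on the events that $b$ is and is not active.

\step{Step 1: Integrability and centering.}
By Proposition~\ref{prop:connect}(i) and \eqref{eq:osc} with $\delta=1/2$,
\[
\|\chi([x])-\chi([0])\|_2\leq C\langle x\rangle^{1/2}.
\]
So $X(f)$ is square integrable. The increments of $x\mapsto\chi([x])$ are stationary, and hence $x\mapsto\E[\chi([x])-\chi([0])]$ is additive. It is also sublinear, so it vanishes. Thus $\E X(f)=0$.

\step{Step 2: A moment bound for the Green's function.}
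For $x\in\Z^d$, define
\[
Z_x:=\nabla G(b,[x])-\nabla\ell(b)\cdot K(b_--x)
\]
if $b$ is an open edge of $\Cl$, and $Z_x:=0$ otherwise. We claim that
\begin{equation}\label{eq:Z}
\|Z_x\|_4\leq C\kappa(b_--x).
\end{equation}
By Lemma~\ref{lem:green}(i), $|Z_x|\leq1+C|\nabla\ell(b)|$ whenever $Z_x\neq0$. So the $Z_x$ have bounded moments, and we may assume that $r:=|b_--x|\geq2$.

Consider the event that $R(x)\leq r/2$ and that $M(y)\leq r/2$ for all $y\in B_{r/2}(x)\cap\Z^d$. Its complement has probability smaller than any power of $r$, and so contributes at most $C\kappa(b_--x)$ to $\|Z_x\|_4$. On the event itself, Theorem~\ref{thm:green}(ii) applies with $y=[x]$, and
\[
|K(b_--[x])-K(b_--x)|\leq CR(x)r^{-d}.
\]
So either $Z_x=0$ or $|Z_x|\leq C\kappa(b_--x)+C|\nabla\ell(b)|R(x)r^{-d}$. This proves \eqref{eq:Z}.

\step{Step 3: Active edges.}
Suppose that $b$ is active. The map $x\mapsto[x]$ is then the same whether $b$ is open or closed. Let $\tilde f(y):=\sum_{x:[x]=y}f(x)$, a finitely supported function on the cluster which sums to zero. By \eqref{eq:dipole} and then Lemma~\ref{lem:green}(ii),
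\[
\partial_bX(f)=-\nabla\ell^{b,0}(b)\sum_y\tilde f(y)v(y)=-\nabla\ell^{b,0}(b)\sum_xf(x)\nabla G^{b,1}(b,[x]).
\]
Comparing with \eqref{eq:T}, we find that
\[
\partial_bX(f)+T_b\,(K*f)(b_-)=-\nabla\ell^{b,0}(b)\sum_xf(x)Z_x^{b,1}.
\]
By H\"older's inequality, \eqref{eq:fe}, and \eqref{eq:Z}, the restriction of this vector to the event that $b$ is active has $L^2$ norm at most $C(|f|*\kappa)(b_-)$.

\step{Step 4: Inactive edges.}
Suppose that $b$ is not active, so that $T_b=0$. By Lemma~\ref{lem:flip}(i), we may normalize so that $\chi^{b,1}=\chi^{b,0}$ on $\Cl^{b,0}$. Then
\[
\partial_bX(f)=\sum_xf(x)\Big(\chi^{b,1}\big([x]^{b,1}\big)-\chi^{b,1}\big([x]^{b,0}\big)\Big).
\]
Both points in the $x$-th term lie within distance $R^{b,0}(x)$ of $x$. By \eqref{eq:osc} and \eqref{eq:fe}, the differences in parentheses have bounded moments.

The $x$-th difference vanishes unless $[x]^{b,1}$ belongs to the finite cluster attached by opening $b$. By Proposition~\ref{prop:connect}(ii), this requires
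\[
|x-b_-|\leq R^{b,0}(x)+R^{b,0}(b_-)+R^{b,0}(b_+)+1,
\]
which has probability smaller than any power of $\langle x-b_-\rangle$. By H\"older's inequality, the $x$-th difference, restricted to the event that $b$ is not active, has $L^2$ norm at most $C\kappa(b_--x)$. Summing over $x$ and adding the bound of Step 3 proves \eqref{eq:dX}.
\end{proof}

\end{document}
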